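\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\lra}{\longrightarrow}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Bs}{\operatorname{Bs}}

\title{Betti Numbers of Calabi--Yau Threefolds\\ and the Second Chern Class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Euler number of a Calabi--Yau threefold is at most
$400\,c_2\cdot H$ in absolute value, for every ample divisor $H$. Using direct
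images under Frobenius, we bound the Betti numbers by a universal multiple of
$c_2\cdot H+(H^3)^{1/3}$. The earlier bounds are linear in $H^3$. In an
appendix we bound the multiplicities of divisors at a very general point.
\end{abstract}

\section{Introduction}

This paper rests on one principle: on a variety with trivial canonical bundle,
an ample line bundle can be used as though it had roots of every order.

We apply it to the problem of controlling the topology of a Calabi--Yau
threefold $X$ by an ample divisor $H$. Two numbers are attached to $H$, the
degree $H^3$ and the value $c_2\cdot H$ of the second Chern class. Kanazawa and
Wilson \cite{KW} studied how such numbers constrain the Euler number $e(X)$,
and showed that for very ample $H$
\[
-36H^3-80\le \tfrac12\,e(X)\le 6H^3+40 .
\]
The Lefschetz theorem then bounds the Betti numbers, again linearly in $H^3$.
We know of no general bound with slower growth in the degree.

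There is reason to expect that the degree is the wrong quantity. By Yau's
theorem \cite{Y}, $c_2\cdot H$ measures the $L^2$ norm of the curvature of the
Ricci-flat metric in the class of $H$, and topology ought to be paid for by
curvature rather than volume. In string theory, the species scale proposal of
van de Heisteeg, Vafa, Wiesner and Wu \cite{HVWW} takes a multiple of
$c_2\cdot H$ as the number of light fields at large volume, while the Hodge
numbers count massless fields. One is led to ask whether there is a universal
constant $C$ such that
\begin{equation}\label{eq:question}
\text{(a)}\quad |e(X)|\le C\,c_2\cdot H ,\qquad\qquad
\text{(b)}\quad b_2(X)+b_3(X)\le C\,c_2\cdot H .
\end{equation}
Since $c_2\cdot H\le 24H^3$ for very ample $H$, these inequalities contain the
linear bounds, up to the value of the constant.

We prove (a), with $C=400$ (Theorem \ref{thm:euler}). This gives (b) for
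threefolds of bounded Picard number. For arbitrary Picard number we prove
(Theorem \ref{thm:betti})
\begin{equation}\label{eq:main}
b_2(X)+b_3(X)\ \le\ C\,(c_2\cdot H)\,
\max\Big\{1,\ \frac{H^3}{(c_2\cdot H)^3}\Big\}^{1/8}.
\end{equation}
Thus (b) holds whenever $H^3\le (c_2\cdot H)^3$, and in all cases the Betti
numbers are at most $C\,(c_2\cdot H+(H^3)^{1/3})$. We have not been able to
remove the last factor in \eqref{eq:main}, so (b) remains open in general.

The roots of $H$ are supplied, after reduction modulo $p$, by direct images of
line bundles under Frobenius (Section \ref{sec:p}). They show that, apart from
a subspace of controlled dimension, $H^1(X,\Omega^1_X)$ is supported on a
divisor of small degree. In Section \ref{sec:bog} we count the components of
such a divisor by applying Bogomolov's inequality to an extension of their
structure sheaves by the cotangent bundle. Several of the techniques are
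borrowed. Estimating the cohomology of Frobenius pull-backs by restriction to
curves goes back to Langer's proof of Bogomolov's inequality \cite{La}, and
deducing vanishing from regularity to Arapura \cite{A}. The relation between
Frobenius direct images and local positivity is that of Musta\c t\u a and
Schwede \cite{MS}. Counting negative divisors with a logarithmic Chern class
inequality is an idea of Miyaoka \cite{Mi}.

Finally, we need to know that divisors cannot be very singular at a very
general point of $X$, unless $X$ is fibred. The argument follows the method of
Nakamaye \cite{N} and Hwang and Keum \cite{HK}, and is given in the Appendix.
Fibred threefolds are covered by the boundedness theorem of Engel, Filipazzi,
Greer, Mauri and Svaldi \cite{EFGMS}. This is used only for the fibred case of
\eqref{eq:main}, and it is the only source of a non-explicit constant.

\section{The Objects}\label{sec:objects}

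\begin{definition}
A Calabi--Yau threefold is a smooth, simply connected, complex projective
threefold $X$ with $K_X\cong\cO_X$. It is called fibred if some Calabi--Yau
threefold birational to $X$ has a surjective morphism onto a projective curve
or surface.
\end{definition}

We write $\Omega$ and $T\cong\Lambda^2\Omega$ for the cotangent and tangent
bundles. Since $h^1(\cO_X)=h^2(\cO_X)=0$, the group $\operatorname{Pic}X$ is
countable and $H^1(X,\Omega)=H^2(X,\CC)=\operatorname{Pic}X\otimes\CC$. Also
\begin{equation}\label{eq:b3}
b_3=2b_2+2-e .
\end{equation}
We use the following known results.
\begin{itemize}
\item If $H$ is ample, then $c_2\cdot H$ is a positive integer \cite{Y} and
$10H$ is very ample \cite{OP}.
\item If a linear system $|D|$ has no fixed component, then after finitely many
flops $D$ becomes nef \cite{Ka1} and semiample \cite{KMM}. The flopped
threefold is smooth, and birational Calabi--Yau threefolds have the same Betti
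numbers \cite{Ko1}.
\item Calabi--Yau threefolds with a surjective morphism onto a curve or surface
form a bounded family \cite{EFGMS}. Hence there is a constant $b_0$ such that
$b_2+b_3\le b_0$ for every fibred $X$.
\end{itemize}
Throughout the paper $A$ is a very ample divisor on $X$, and
\[
V=A^3,\qquad c=c_2\cdot A\ge1 .
\]
We write $G(i)$ for $G\otimes\cO_X(iA)$. The degree of a divisor $D$ is
$\deg D=D\cdot A^2$.

\begin{lemma}\label{lem:moving}
Suppose that $X$ is not fibred. If $h^0(X,D)\ge2$, then $\vol(D)\ge1$ and
$\deg D\ge V^{2/3}$.
\end{lemma}

\begin{proof}
After flops, the moving part of $|D|$ becomes a non-zero semiample divisor $D'$
on a Calabi--Yau threefold. It is big because $X$ is not fibred. Hence
$\vol(D)\ge D'^3\ge1$. The second claim follows from the Khovanskii--Teissier
inequality $D\cdot A^2\ge\vol(D)^{1/3}V^{2/3}$.
\end{proof}

The next result is proved in the Appendix.

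\begin{prop}\label{prop:width}
Suppose that $X$ is not fibred, and let $x\in X$ be very general. Then
$\mult_x\Delta\le3V^{1/3}$ for every effective $\QQ$-divisor
$\Delta\sim_\QQ A$.
\end{prop}

\noindent{\bf Remark.} We shall use this in a dual form, which survives
reduction modulo $p$. Let $\sigma$ be the blow-up of $x$, with exceptional
divisor $E_x$. By the proposition, $\sigma^*A-4V^{1/3}E_x$ is not
pseudo-effective. By \cite{BDPP} the blow-up is therefore covered by a family
of irreducible curves $\Gamma$ with
\begin{equation}\label{eq:gamma}
\sigma^*A\cdot\Gamma<4V^{1/3}\,E_x\cdot\Gamma .
\end{equation}

\section{Stability}\label{sec:stab}

The slope of a torsion free sheaf $G$ on $X$ is $\deg c_1(G)$ divided by the
rank. The bundles $\Omega$ and $T$ carry Hermitian--Einstein metrics \cite{Y},
so they are semistable of slope zero. If $G$ is semistable of rank $r$ and
degree $d$, then Bogomolov's inequality \cite[Theorem 7.3.1]{HL} and the Hodge
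index theorem give
\begin{equation}\label{eq:bog}
\ch_2(G)\cdot A\ \le\ \frac{c_1(G)^2\cdot A}{2r}\ \le\ \frac{d^2}{2V}.
\end{equation}
By the Mehta--Ramanathan theorem \cite[Theorem 7.2.1]{HL}, we can fix a multiple
$B=mA$, a smooth surface $S\in|B|$ and a smooth curve $\Sigma\in|B|_S|$ such
that $\Omega|_\Sigma$ and $T|_\Sigma$ are semistable.

In characteristic $p$, semistability is not preserved by the absolute Frobenius
morphism $F$. Its failure is measured as follows.

\begin{definition}
For a vector bundle $G$ on a smooth projective curve in characteristic $p$, let
$\mu_{\max}(G)$ be the largest slope of a subbundle, and put
\[
L_{\max}(G)=\lim_{i\to\infty}p^{-i}\mu_{\max}\big((F^i)^*G\big).
\]
\end{definition}

Clearly $\mu_{\max}\le L_{\max}$ and $L_{\max}(F^*G)=pL_{\max}(G)$. We need two
further properties \cite[Corollary 2.5, Theorems 2.7 and 6.1]{La}.
\begin{itemize}
\item $L_{\max}(G_1\otimes G_2)=L_{\max}(G_1)+L_{\max}(G_2)$.
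\item If $G$ is semistable of rank $3$ and degree $0$, then
$L_{\max}(G)\le\kappa/p$, where $\kappa>0$ depends only on the genus of the
curve.
\end{itemize}

\section{Characteristic $p$ Description and Cohomology Estimates}\label{sec:p}

We begin with a resolution in characteristic zero whose degrees do not depend
on $X$.

\begin{lemma}\label{lem:res}
For $E=\Omega$ and for $E=T$ there is an exact sequence of vector bundles
\begin{equation}\label{eq:res}
0\lra E\lra\cO_X(16)^{\oplus a}\lra Q\lra0
\end{equation}
in which $Q$ is a subbundle of some $\cO_X(20)^{\oplus a'}$.
\end{lemma}

\begin{proof}
Griffiths' vanishing theorem \cite[\S7.3]{Laz} says that
$K_X\otimes G\otimes\det G\otimes\cO_X(i)$ has no higher cohomology if $G$ is
globally generated and $i\ge1$. We apply it to $G=\Omega(2)$ and
$G=T(3)=(\Lambda^2\Omega)(3)$, which are quotients of globally generated bundles
on projective space. It follows that $E^*(i)$ has no higher cohomology for
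$i\ge13$. So $E^*(16)$ is $0$-regular in the sense of Castelnuovo and Mumford.

Let $\cK$ be the kernel of the surjection
$H^0(E^*(16))\otimes\cO_X\to E^*(16)$. By regularity, the map
$H^0(E^*(16))\otimes H^0(\cO_X(3))\to H^0(E^*(19))$ is onto. Together with
Kodaira vanishing, this gives $H^1(\cK(3))=H^2(\cK(2))=H^3(\cK(1))=0$. Hence
$\cK(4)$ is globally generated, and we take $Q=\cK^*(16)$.
\end{proof}

Choose a finitely generated subring $R\subset\CC$ over which $X,A,S,\Sigma$, a
trivialization of $K_X$, and the data of Lemma \ref{lem:res} are defined. If
$X$ is not fibred, we include the point $x$ and the covering family in
\eqref{eq:gamma}. After localizing $R$, all these data keep their properties on
every geometric fibre, including the semistability of $\Omega|_\Sigma$ and
$T|_\Sigma$.

For the rest of this section $X$ denotes the geometric fibre over a closed point
of $\operatorname{Spec}R$. Its ground field $k$ has characteristic $p$, which we
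take to be large. The constants implied by $O(\cdot)$ may depend on the model
over $R$, and on the number $\theta$ chosen below, but not on the closed point.
We put $j_+=\max\{j,0\}$.

By Section \ref{sec:stab}, the inequality
\begin{equation}\label{eq:adm}
\mu_{\max}(G|_\Sigma)\le4\kappa
\end{equation}
holds for $G=F^*T$, and for every subbundle $G$ of $\Omega^{\otimes i}$ or of
$F^*\Omega\otimes\Omega^{\otimes i}$ with $0\le i\le3p$.

\begin{lemma}\label{lem:h0}
Let $G$ be a vector bundle of rank $r$ on $X$ which satisfies \eqref{eq:adm}.
Then, with constants independent of $G$,
\begin{align*}
h^0(S,G(jB))&\le r\big(\tfrac12j_+^2B^3+O(j_++1)\big),\\
h^0(X,G(jB))&\le r\big(\tfrac16j_+^3B^3+O(j_+^2+1)\big).
\end{align*}
Moreover, every subsheaf $G'\subset G$ of rank $r'$ has
$c_1(G')\cdot B^2\le4\kappa r'$.
\end{lemma}

\begin{proof}
On the curve we have $h^0(\Sigma,G(jB))\le r(jB^3+4\kappa+1)_+$, since a
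non-zero section cannot have more than $jB^3+4\kappa$ zeros. The restriction
sequences give
\[
h^0(S,G(jB))\le\sum_{i\le j}h^0(\Sigma,G(iB)),\qquad
h^0(X,G(jB))\le\sum_{i\le j}h^0(S,G(iB)),
\]
and the two estimates follow. By semicontinuity, \eqref{eq:adm} also holds on a
general intersection of two members of $|B|$. Restricting $G'$ to such a curve
proves the last claim.
\end{proof}

In the next estimate the degree $V$ cancels.

\begin{prop}\label{prop:h1}
Let $E$ be $\Omega$ or $T$, and let $0\le j\le p$. Then
\[
h^1(X,F^*E\otimes\cO_X(jB))\le(20p+jm)\,p^2c+O(p^2).
\]
\end{prop}

\begin{proof}
Write $G=F^*E$, and let $|i|\le21p$. Since $K_S=B|_S$, Serre duality and Lemma
\ref{lem:h0} give
\[
h^0(S,G(iB))+h^2(S,G(iB))\le\tfrac32i^2B^3+O(p).
\]
We have $c_1(G)=0$ and $\ch_2(G)\cdot B=-p^2mc$. So by Riemann--Roch
\[
\chi(S,G(iB))=\tfrac32i^2B^3-p^2mc+O(p).
\]
Subtracting, we find
\begin{equation}\label{eq:h1S}
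h^1(S,G(iB))\le p^2mc+O(p).
\end{equation}

Now pull back \eqref{eq:res} by $F$, and let $n>20p$. Then
$H^0((F^*Q)(-n))=0$, because $F^*Q\subset\cO_X(20p)^{\oplus a'}$. Also
$H^1(\cO_X(16p-n))=0$ for large $p$, by duality and Serre vanishing over $R$.
Hence $H^1(X,G(i_0B))=0$ for $i_0=-\lfloor20p/m\rfloor-1$. Therefore
\[
h^1(X,G(jB))\le\sum_{i_0<i\le j}h^1(S,G(iB)),
\]
and \eqref{eq:h1S} completes the proof.
\end{proof}

We can now define the substitute for a root of $A$.

\begin{definition}\label{def:M}
Fix a real number $0<\theta\le10^{-4}$, and let $\epsilon=(\theta/V)^{1/3}$. Put
\[
j=\lfloor\epsilon p/m\rfloor,\qquad L=\cO_X(jB),\qquad M=F_*L .
\]
\end{definition}

The vector bundle $M$ has rank $p^3$. It behaves like a sum of $p^3$ line
bundles of class $\epsilon A$, in the following sense.

\begin{prop}\label{prop:M}
The bundle $M$ has these properties.
\begin{enumerate}
\item $h^0(M)=\frac16\theta p^3+O(p^2)$.
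\item Every non-zero subsheaf of $M$ has slope at most $\epsilon V+O(1/p)$.
\item $h^0(\Omega\otimes M\otimes M)\le4\theta p^6+O(p^5)$.
\item $h^1(\Omega\otimes M)\le21\,c\,p^3+O(p^2)$.
\item If the original threefold is not fibred, then the evaluation map
$H^0(M)\otimes\cO_X\to M$ is injective.
\end{enumerate}
\end{prop}

\begin{proof}
Part 1 is Riemann--Roch and Serre vanishing for $L$. Part 4 is Proposition
\ref{prop:h1}, since $\Omega\otimes M=F_*(F^*\Omega\otimes L)$ and $jm\le p$.

By \cite[Theorem 3.7]{S}, the bundle $F^*M$ has a filtration with quotients
$L\otimes G_i$, $0\le i\le3(p-1)$, where $G_i$ is a subbundle of
$\Omega^{\otimes i}$. If $G'\subset M$ has rank $r'$, then $F^*G'\subset F^*M$
because $F$ is flat. So Lemma \ref{lem:h0} gives
$p\,c_1(G')\cdot B^2\le r'(jB^3+4\kappa)$, which is part 2. The same lemma gives
\[
h^0(\Omega\otimes M\otimes M)
\le\sum_ih^0(F^*\Omega\otimes G_i\otimes L^2)
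\le3p^3\big(\tfrac16(2j)^3B^3+O(p^2)\big).
\]
As $j^3B^3\le\theta p^3$, this is part 3.

For part 5, let $s$ be a non-zero section of $L$. The strict transform of its
divisor meets $\Gamma$ non-negatively, so \eqref{eq:gamma} gives
\[
\mult_xs<4V^{1/3}jm\le4\theta^{1/3}p<p .
\]
The fibre of $M$ at $x$ is $L/\mathfrak m_x^{[p]}L$, and
$\mathfrak m_x^{[p]}\subset\mathfrak m_x^p$. Thus the evaluation map is
injective on the fibre at $x$, and hence as a map of sheaves.
\end{proof}

\section{Bogomolov Inequality}\label{sec:bog}

In this section we work over $\CC$. For an effective divisor $D$, let
\[
\iota_D:H^1(X,\Omega)\lra H^1(X,\Omega(D))
\]
be the natural map. We prove the following result.

\begin{thm}\label{thm:kernel}
Suppose that $X$ is not fibred and that $\deg D\le\delta<\frac16V^{2/3}$. Then
\[
\dim\ker\iota_D\le9c+5\delta\sqrt{c/V}.
\]
\end{thm}

The proof requires two lemmas. The first does not use the hypothesis on $X$.

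\begin{lemma}\label{lem:count}
Let $D_1,\dots,D_n$ be prime divisors with linearly independent classes, and
let $d=\sum\deg D_i$. Then $n\le3c+2d^2/V$.
\end{lemma}

\begin{proof}
Let $I$ be the set of indices with $D_i^2\cdot A<0$, and let $f_i$ be a local
equation of $D_i$. Let $\Omega'$ be the sheaf of rational $1$-forms generated by
$\Omega$ and the forms $df_i/f_i$, $i\in I$. It is an extension
\[
0\lra\Omega\lra\Omega'\lra\bigoplus_{i\in I}\cO_{D_i}\lra0 .
\]
Indeed, the forms $df_i/f_i$ define a surjection
$\bigoplus\cO_{D_i}\to\Omega'/\Omega$, which is injective at the generic point
of each $D_i$ and hence injective. Thus
\[
\ch_2(\Omega')\cdot A=-c-\tfrac12\sum_{i\in I}D_i^2\cdot A\ \ge\ -c+\tfrac12|I| .
\]
Since $\Omega$ is semistable of degree zero, every torsion free quotient of
$\Omega'$ has non-negative degree. So the Harder--Narasimhan factors of
$\Omega'$ have non-negative degrees, whose sum is at most $d$. Applying
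\eqref{eq:bog} to each factor gives $\ch_2(\Omega')\cdot A\le d^2/2V$.
Therefore $|I|\le2c+d^2/V$.

Let $n'=n-|I|$. The form $(D,D')\mapsto D\cdot D'\cdot A$ has signature
$(1,b_2-1)$, so it is not positive semidefinite on any plane. Hence
$D_i\cdot D_l\cdot A\ge1$ for distinct $i,l\notin I$, and
\[
n'(n'-1)\le\Big(\sum_{i\notin I}D_i\Big)^2\cdot A\le d^2/V .
\]
It follows that $n'\le1+d^2/V\le c+d^2/V$.
\end{proof}

\begin{lemma}\label{lem:span}
Under the hypotheses of Theorem \ref{thm:kernel}, a subspace of codimension at
most $3$ in $\ker\iota_D$ lies in the span of the components of $D$.
\end{lemma}

\begin{proof}
We first show that $h^0(T(2D))\le3$. Let $G\subset T(2D)$ be the subsheaf
generated by the global sections, and let $r\le3$ be its rank. Since $T$ is
semistable, $\deg c_1(G)\le6\delta<V^{2/3}$. So $h^0(\det G)\le1$ by Lemma
\ref{lem:moving}. Choose sections $s_1,\dots,s_r$ which form a basis of $G$ at
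the generic point. By Cramer's rule, the coefficients of any other section in
this basis are ratios of sections of $\det G$. They are therefore constant, and
$h^0(T(2D))=r$.

Choose line bundles whose classes form a basis of $H^1(X,\Omega)$, and trivialize
them on an affine cover. The logarithmic derivatives of the transition functions
represent each $\alpha\in H^1(X,\Omega)$ by a cocycle $(\alpha_{uv})$ of closed
forms. For $\alpha\in\ker\iota_D$ we can write $\alpha_{uv}=\beta_v-\beta_u$,
where the $\beta_u$ are sections of $\Omega(D)$ depending linearly on $\alpha$.
The forms $d\beta_u$ glue to a section of $(\Lambda^2\Omega)(2D)=T(2D)$. So the
$\beta_u$ are closed for all $\alpha$ in a subspace of codimension at most $3$.
Such an $\alpha$ restricts to zero in the de Rham cohomology
$H^2(X\setminus D,\CC)$, and is thus a combination of the components of $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kernel}]
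Let $l$ be the dimension of the span of the components of $D$, and choose $l$
independent components. Suppose that $l\ge6c$. The $6c$ of smallest degree among
them have total degree at most $6c\delta/l$. Lemma \ref{lem:count} gives
$3c\le72c^2\delta^2/(l^2V)$, that is, $l^2\le24c\,\delta^2/V$. So in all cases
$l\le6c+5\delta\sqrt{c/V}$. By Lemma \ref{lem:span},
$\dim\ker\iota_D\le l+3\le l+3c$.
\end{proof}

\section{The Topological Bounds}\label{sec:main}

\subsection{The Euler Number}

\begin{thm}\label{thm:euler}
Let $X$ be a Calabi--Yau threefold. Then $|e(X)|\le40\,c_2\cdot A$ for every
very ample divisor $A$, and
\[
|e(X)|\le400\,c_2\cdot H
\]
for every ample divisor $H$. In particular
$h^{2,1}(X)\le b_2(X)+200\,c_2\cdot H$.
\end{thm}

\begin{proof}
On a reduction modulo $p$, Riemann--Roch gives
$\chi(F^*T)=p^3\ch_3(T)=\frac12p^3e(X)$. By Serre duality,
\[
\chi(F^*T)=h^0(F^*T)-h^1(F^*T)+h^1(F^*\Omega)-h^0(F^*\Omega).
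\]
The outer terms are $O(1)$ by Lemma \ref{lem:h0}. By Proposition \ref{prop:h1},
each $h^1$ lies between $0$ and $20cp^3+O(p^2)$. Letting $p\to\infty$ gives
$|e(X)|\le40c$. For the second inequality take $A=10H$. The third follows from
$e=2(b_2-h^{2,1})$.
\end{proof}

\subsection{The Betti Numbers}

Theorem \ref{thm:kernel} bounds the kernel of $\iota_D$ for every divisor of
small degree. We now find such a divisor for which the image is small as well.

\begin{prop}\label{prop:image}
Suppose that $X$ is not fibred, and let $0<\theta\le10^{-4}$. There is an
effective divisor $D$ on $X$, possibly zero, such that
\begin{equation}\label{eq:D}
\deg D\le3\,\theta^{1/3}V^{2/3},\qquad
\operatorname{rank}\iota_D\le1100\,c/\theta .
\end{equation}
\end{prop}

\begin{proof}
In the first two steps we work on a reduction modulo a large prime $p$, with
$M$ as in Definition \ref{def:M}.

\medskip\noindent\emph{Step 1: construction of $D$.}
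Put $N=h^0(M)$ and $n=\lfloor N/2\rfloor$, so that
$n=\frac1{12}\theta p^3+O(p^2)$. By Proposition \ref{prop:M}(5),
$H^0(M)\otimes\cO_X$ is a subsheaf of $M$. Let $\cK$ be its saturation.

For a prime divisor $P$, let $\cO_P$ be the local ring of $X$ at the generic
point of $P$, with uniformizer $z$. There are a basis $v_1,\dots,v_N$ of
$H^0(M)\otimes\cO_P$ and integers $0\le e_1(P)\le\dots\le e_N(P)$ such that the
elements $z^{-e_i(P)}v_i$ form a basis of $\cK_P$. These integers vanish for all
but finitely many $P$, and $c_1(\cK)=\sum_P\sum_ie_i(P)\,P$. Define
\[
D=\sum_Pe_n(P)\,P .
\]
Since $e_n(P)\le\frac2N\sum_ie_i(P)$, Proposition \ref{prop:M}(2) gives
$\deg D\le2\epsilon V+O(1/p)$. As $\epsilon V=\theta^{1/3}V^{2/3}$, the first
inequality in \eqref{eq:D} holds for large $p$.

Let $U\subset H^0(M)$ be a general subspace of dimension $n$, and put
$\cU=U\otimes\cO_X\subset M$. We claim that its saturation satisfies
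\begin{equation}\label{eq:sat}
\cU^{\rm sat}\subset\cU(D).
\end{equation}
It is enough to check this at each $P$. If all $e_i(P)$ vanish, then $\cU$ is
saturated at $P$. At each of the finitely many other $P$, we require that the
projection of $U\otimes\cO_P$ to $\bigoplus_{i\le n}\cO_Pv_i$ be an isomorphism.
This is an open condition on $U$. It is non-empty, because it holds for the span
of some $n$ vectors out of any $k$-basis of $H^0(M)$. The projection maps
$\cU^{\rm sat}_P\subset\cK_P$ into $z^{-e_n(P)}\bigoplus_{i\le n}\cO_Pv_i$, and
\eqref{eq:sat} follows.

\medskip\noindent\emph{Step 2: the rank of $\iota_D$.}
Let $\cI$ and $\cJ$ be the intersection and the sum of the subsheaves
$M\otimes\cU$ and $\cU\otimes M$ of $M\otimes M$. Each of these two subsheaves
is isomorphic to $M^{\oplus n}$, so there is an exact sequence
\[
0\lra\cI\lra M^{\oplus2n}\lra\cJ\lra0 .
\]
Since $\cJ\subset M\otimes M$, it gives
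\[
h^1(\Omega\otimes\cI)\le h^0(\Omega\otimes M\otimes M)+2n\,h^1(\Omega\otimes M).
\]
At the generic point of $X$, the sheaf $\cI$ equals $\cU\otimes\cU$. So $\cI$
lies in the saturation of $\cU\otimes\cU$ in $M\otimes\cU$, which is
$\cU^{\rm sat}\otimes\cU$. By \eqref{eq:sat},
\[
\cO_X^{\oplus n^2}=\cU\otimes\cU\ \subset\ \cI\ \subset\ \cO_X(D)^{\oplus n^2}.
\]
The direct sum of $n^2$ copies of $\iota_D$ therefore factors through
$H^1(\Omega\otimes\cI)$. By Proposition \ref{prop:M}(3) and (4),
\[
\operatorname{rank}\iota_D
\le\frac{h^0(\Omega\otimes M\otimes M)}{n^2}+\frac{2h^1(\Omega\otimes M)}n
\le\frac{576+504c}{\theta}+O(1/p).
\]
As $c\ge1$, the second inequality in \eqref{eq:D} holds for large $p$.

\medskip\noindent\emph{Step 3: return to characteristic zero.}
The effective divisors of degree at most $3\theta^{1/3}V^{2/3}$ on the geometric
fibres of our model are parametrized by a scheme of finite type over $R$. The
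locus where $\operatorname{rank}\iota_D\le1100c/\theta$ is constructible, and so
is its image in $\operatorname{Spec}R$. By Steps 1 and 2, the image contains
every closed point of large residue characteristic. Hence it contains the
generic point, and the required divisor exists over $\CC$.
\end{proof}

We can now prove the bound for the Betti numbers.

\begin{thm}\label{thm:betti}
There is a constant $C$ with the following property. Let $H$ be an ample divisor
on a Calabi--Yau threefold $X$, and put $w=\max\{1,\,H^3/(c_2\cdot H)^3\}$. Then
\[
b_2(X)+b_3(X)\ \le\ C\,w^{1/8}\,c_2\cdot H\ \le\
C\max\big\{c_2\cdot H,\ (H^3)^{1/3}\big\}.
\]
If $X$ is not fibred, one can take $C=10^9$.
\end{thm}

\begin{proof}
The second inequality holds because $w^{1/8}\le w^{1/3}$. If $X$ is fibred, the
first holds with $C=b_0$.

Suppose that $X$ is not fibred, and take $A=10H$. Then $w=\max\{1,V/c^3\}$. Let
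$\theta=10^{-4}w^{-1/8}$, and let $D$ be given by Proposition \ref{prop:image}.
Since $3\theta^{1/3}<\frac16$, Theorem \ref{thm:kernel} applies with
$\delta=3\theta^{1/3}V^{2/3}$. We obtain
\[
b_2=\operatorname{rank}\iota_D+\dim\ker\iota_D
\le\frac{1100\,c}{\theta}+9c+15\,\theta^{1/3}c^{1/2}V^{1/6}.
\]
We have $c^{1/2}V^{1/6}\le c\,w^{1/6}$ and $15\,\theta^{1/3}\le w^{-1/24}$. So
the last term is at most $c\,w^{1/8}$, and
\[
b_2\le2\cdot10^7\,c\,w^{1/8}=2\cdot10^8\,w^{1/8}\,c_2\cdot H .
\]
By \eqref{eq:b3} and Theorem \ref{thm:euler},
$b_2+b_3\le3b_2+2+400\,c_2\cdot H$, which completes the proof.
\end{proof}

\noindent{\bf Remarks.}
\begin{enumerate}
\item The factor $w^{1/8}$ comes only from prime divisors which do not move.
Suppose that $X$ is not fibred and that $h^0(X,P)\ge2$ for every prime divisor
$P$. Then $D=0$ in Proposition \ref{prop:image}, by Lemma \ref{lem:moving}.
Taking $\theta=10^{-4}$, we obtain \eqref{eq:question}(b) for such $X$ and every
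ample $H$.
\item The number $w$ does not change when $H$ is replaced by a multiple. It is
not bounded in general. On a crepant resolution of a quotient of an abelian
threefold with isolated singularities, it tends to infinity as the ray of $H$
approaches the pull-back of an ample class.
\end{enumerate}

\appendix
\section{Multiplicities at a Very General Point}

\subsection{Two Tools}

In this Appendix we work over $\CC$, and $\Delta$ always denotes an effective
$\QQ$-divisor with $\Delta\sim_\QQ A$. For $x\in X$ and a rational number $s>0$,
let $\Bs_s(x)$ be the intersection of the supports of all $\Delta$ with
$\mult_x\Delta\ge s$. These closed sets increase with $s$.

The first tool is the differentiation lemma of Ein, K\"uchle and Lazarsfeld
\cite[Proposition 2.3]{EKL}, in the form used by Nakamaye \cite[Lemma 1.3]{N}.

\begin{lemma}\label{lem:diff}
Let $x$ be very general, let $s<s'$ be positive rational numbers, and let $Z$ be
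an irreducible subvariety with $x\in Z\subset\Bs_s(x)$. If $\mult_x\Delta\ge s'$,
then $\mult_Z\Delta\ge s'-s$.
\end{lemma}

The second is Kawamata's subadjunction theorem for curves (\cite{Ka2}; see
\cite[Theorem 8.6.1]{Ko2} for pairs which are log canonical only generically).

\begin{lemma}\label{lem:subadj}
Let $Z\subset X$ be an irreducible curve of geometric genus $g$, and let $\Theta$
be an effective $\QQ$-divisor. Suppose that, near the generic point of $Z$, the
pair $(X,\Theta)$ is log canonical and its non-klt locus is $Z$. Then
$2g-2\le(K_X+\Theta)\cdot Z$.
\end{lemma}

\subsection{Proof of Proposition \ref{prop:width}}

Suppose that the proposition is false. Then there is a rational number
$t>V^{1/3}$ such that every very general point $x$ admits a divisor $\Delta_x$
with $\mult_x\Delta_x\ge3t$. In particular $\Bs_{2t}(x)\ne X$.

\medskip\noindent\emph{Step 1: $\Bs_{2t}(x)$ contains no surface through $x$.}
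Suppose that $Z$ is such a surface. Since $\operatorname{Pic}X$ is countable,
only countably many prime divisors have $h^0=1$, and $x$ lies on none of them.
So $\vol(Z)\ge1$ by Lemma \ref{lem:moving}. By Lemma \ref{lem:diff},
$\Delta_x-tZ$ is effective. Hence $V\ge t^3\vol(Z)\ge t^3$, a contradiction.

\medskip\noindent\emph{Step 2: $X$ is rationally fibred by curves $Z$ with
$A\cdot Z<t$.}
Call an irreducible curve $Z$ short at a point $y$ if $A\cdot Z<t\mult_yZ$. Such
a curve lies in $\Bs_t(y)$. There is one at every point $y$, because on the
blow-up of $y$ the class $\sigma^*A-tE_y$ has negative cube and so is not nef.

Let $Z$ be short at a very general point $x$. By Step 1 it is a component of
$\Bs_{2t}(x)$. Let $y$ be a smooth point of $Z$ which lies on no other component.
By Lemma \ref{lem:diff}, every $\Delta$ with $\mult_x\Delta\ge2t$ has
$\mult_y\Delta\ge t$. Hence every curve which is short at $y$ lies in
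$\Bs_{2t}(x)$, and so equals $Z$. It follows that $A\cdot Z<t$, and that $Z$ is
the only irreducible curve through $y$ with this property.

The irreducible curves with $A\cdot Z<t$ form a bounded family, and one of them
passes through every very general point. Choose an irreducible locally closed
subvariety $Y$ of the Chow variety which parametrizes such curves and whose
universal curve dominates $X$. By the previous paragraph, the map from the
universal curve to $X$ is generically injective, and so birational. We obtain a
rational map $X\dashrightarrow Y$ to a surface, whose general fibre is one of
these curves.

\medskip\noindent\emph{Step 3: the general fibre has genus at most one.}
Let $Z$ be the fibre through a very general point $x$. For $q$ large and
divisible, the members of $|qA|$ with multiplicity at least $2tq$ at $x$ form a
linear system with base locus $\Bs_{2t}(x)$. Let $q\Delta$ be a general member,
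where $q>2/t$. By Bertini's theorem, $(X,\frac2t\Delta)$ is klt outside
$\Bs_{2t}(x)$. By Lemma \ref{lem:diff}, $\mult_Z\Delta\ge t$. So the log canonical
threshold $\lambda$ of $\Delta$ at the generic point of $Z$ is at most $2/t$.
Since $Z$ is a component of $\Bs_{2t}(x)$, Lemma \ref{lem:subadj} applies to
$\lambda\Delta$ and gives
\[
2g-2\le\lambda\,A\cdot Z<2 .
\]

\medskip\noindent\emph{Step 4: conclusion.}
Choose a projective model $\overline Y$ of $Y$, and a birational morphism
$\pi:X'\to X$ from a smooth projective threefold with a morphism
$f:X'\to\overline Y$. Let $Z'$ be a general fibre of $f$. By Step 3,
$K_{X'}\cdot Z'\le0$. But $K_{X'}$ is a combination of all the
$\pi$-exceptional divisors with positive coefficients, so $Z'$ meets none of
them. Let $D=\pi_*f^*D_0$, where $D_0$ is very ample on $\overline Y$. Then
$h^0(X,D)\ge2$, while $D$ has degree zero on the covering family of curves
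$\pi(Z')$. So $D$ is not big, which contradicts Lemma \ref{lem:moving}. \qed

\begin{thebibliography}{EFGMS}

\bibitem[A]{A} D. Arapura, \textit{Frobenius amplitude and strong vanishing
theorems for vector bundles}, with an appendix by D. Keeler, Duke Math. J.
\textbf{121}, 231--267 (2004).

\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell,
\textit{The pseudo-effective cone of a compact K\"ahler manifold and varieties
of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22}, 201--248 (2013).

\bibitem[EFGMS]{EFGMS} P. Engel, S. Filipazzi, F. Greer, M. Mauri and R. Svaldi,
\textit{Boundedness of some fibered K-trivial varieties}, preprint,
arXiv:2507.00973 (2025).

\bibitem[EKL]{EKL} L. Ein, O. K\"uchle and R. Lazarsfeld, \textit{Local
positivity of ample line bundles}, J. Differential Geom. \textbf{42}, 193--219
(1995).

\bibitem[HK]{HK} J.-M. Hwang and J. Keum, \textit{Seshadri-exceptional
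foliations}, Math. Ann. \textbf{325}, 287--297 (2003).

\bibitem[HL]{HL} D. Huybrechts and M. Lehn, \textit{The Geometry of Moduli Spaces
of Sheaves}, second edition, Cambridge University Press, 2010.

\bibitem[HVWW]{HVWW} D. van de Heisteeg, C. Vafa, M. Wiesner and D. H. Wu,
\textit{Moduli-dependent species scale}, arXiv:2212.06841 (2022).

\bibitem[Ka1]{Ka1} Y. Kawamata, \textit{On the cone of divisors of Calabi--Yau
fiber spaces}, Internat. J. Math. \textbf{8}, 665--687 (1997).

\bibitem[Ka2]{Ka2} Y. Kawamata, \textit{Subadjunction of log canonical divisors
II}, Amer. J. Math. \textbf{120}, 893--899 (1998).

\bibitem[KMM]{KMM} S. Keel, K. Matsuki and J. McKernan, \textit{Log abundance
theorem for threefolds}, Duke Math. J. \textbf{75}, 99--119 (1994); correction,
\textbf{122}, 625--630 (2004).

\bibitem[Ko1]{Ko1} J. Koll\'ar, \textit{Flops}, Nagoya Math. J. \textbf{113},
15--36 (1989).

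\bibitem[Ko2]{Ko2} J. Koll\'ar, \textit{Kodaira's canonical bundle formula and
adjunction}, in: Flips for 3-folds and 4-folds, Oxford University Press, 2007,
134--162.

\bibitem[KW]{KW} A. Kanazawa and P. M. H. Wilson, \textit{Trilinear forms and
Chern classes of Calabi--Yau threefolds}, Osaka J. Math. \textbf{51}, 203--213
(2014).

\bibitem[La]{La} A. Langer, \textit{Semistable sheaves in positive
characteristic}, Ann. of Math. \textbf{159}, 251--276 (2004).

\bibitem[Laz]{Laz} R. Lazarsfeld, \textit{Positivity in Algebraic Geometry I,
II}, Springer, 2004.

\bibitem[Mi]{Mi} Y. Miyaoka, \textit{The maximal number of quotient singularities
on surfaces with given numerical invariants}, Math. Ann. \textbf{268}, 159--171
(1984).

\bibitem[MS]{MS} M. Musta\c t\u a and K. Schwede, \textit{A Frobenius variant of
Seshadri constants}, Math. Ann. \textbf{358}, 861--878 (2014).

\bibitem[N]{N} M. Nakamaye, \textit{Seshadri constants at very general points},
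Trans. Amer. Math. Soc. \textbf{357}, 3285--3297 (2005).

\bibitem[OP]{OP} K. Oguiso and T. Peternell, \textit{On polarized canonical
Calabi--Yau threefolds}, Math. Ann. \textbf{301}, 237--248 (1995).

\bibitem[S]{S} X. Sun, \textit{Direct images of bundles under Frobenius
morphism}, Invent. Math. \textbf{173}, 427--447 (2008).

\bibitem[Y]{Y} S.-T. Yau, \textit{On the Ricci curvature of a compact K\"ahler
manifold and the complex Monge--Amp\`ere equation I}, Comm. Pure Appl. Math.
\textbf{31}, 339--411 (1978).

\end{thebibliography}
\end{document}
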